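\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
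\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\Cl}{\mathit{Cl}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Monotone six-manifolds]{Modularity and boundedness\\ for monotone symplectic six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a closed monotone symplectic six-manifold which has a nonzero Gromov-Witten invariant through two points, and satisfies hard Lefschetz in degree two. We prove that its second Betti number is at most $107$. For $b_2 \geq 3$, we show that the Hodge index theorem holds, and that the Laplace transform of the quantum connection is the uniformizing variation of Hodge structure of an orthogonal modular variety, which belongs to a finite list. In particular, that connection is of geometric origin. No group action or anticanonical divisor is assumed. The proof combines quantum Steenrod operations with the rigidity of harmonic metrics.
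\end{abstract}

\maketitle

\section{Introduction}
Fano threefolds form a bounded family. We prove a boundedness statement for their symplectic counterparts, by showing that the quantum connection is modular. Section \ref{subsec:setup} introduces the problem and the connections involved. The results are in Section \ref{subsec:new}, and Section \ref{subsec:method} explains where the ingredients come from.

\subsection{The setup}\label{subsec:setup}
Let $M$ be a closed connected symplectic manifold with $[\omega_M] = c_1$, where $c_1 = c_1(M)$. How close is $M$ to being a Fano variety? In real dimension four it is a del Pezzo surface \cite{ohta-ono}, while in dimension twelve there are non-K\"ahler examples \cite{fine-panov}. In dimension six the question is open. Fano threefolds have $b_2 \leq 10$ \cite{mori-mukai}. On the symplectic side, the results in this direction that we know of assume a Hamiltonian group action; see \cite{lindsay-panov, charton-kessler, ksz}.

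From now on $\dim_{\bR} M = 6$. Write $H = H^0 \oplus H^2 \oplus H^4 \oplus H^6$ for the even cohomology with complex coefficients, $(\cdot,\cdot)$ for the Poincar\'e pairing, and $b = b_2(M)$.

\begin{definition} \label{th:hypotheses}
(i) $M$ is {\em Lefschetz} if $c_1 \smile \cdot: H^2 \rightarrow H^4$ is an isomorphism.

(ii) $M$ is {\em rationally connected} if some genus zero Gromov-Witten invariant $\langle \pt,\pt,x_1,\dots,x_k\rangle_A$, with $k \geq 0$ and $x_i \in H$, is nonzero.
\end{definition}

Every Fano threefold has both properties, the second one by \cite{tian}.

Let $\Lambda = H_2(M;\bZ)/\mathit{torsion}$, and let $T = \mathrm{Spec}\,\bC[\Lambda]$ be the torus with characters $Q^A$. For $\alpha \in H^2$, let $C_\alpha = C_\alpha(Q)$ be the small quantum product with $\alpha$, and set $\partial_\alpha Q^A = \alpha(A)Q^A$. By monotonicity, $C_\alpha$ is a Laurent polynomial. The quantum connection is the flat algebraic connection
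\begin{equation} \label{eq:quantum}
\nabla_\alpha = \partial_\alpha + C_\alpha \quad \text{on } H \otimes \cO_T.
\end{equation}
Its Laplace transform can be written down explicitly. Let $\deg$ act on $H^{2k}$ as multiplication by $k$. Over $U = \{\det(1-C_{c_1}) \neq 0\} \subset T$, set $K = (1-C_{c_1})^{-1}$ and
\begin{equation} \label{eq:regularized}
\hat\nabla_\alpha = \partial_\alpha + (2-\deg)KC_\alpha, \qquad \langle x,y \rangle = (x,Ky).
\end{equation}
These are a version of Dubrovin's second structure connection and intersection form \cite{dubrovin}. By the {\em regularized connection}, we mean the restriction of $\hat\nabla$ to the filtered bundle
\begin{equation} \label{eq:v}
\cV = (H^0 \oplus H^2 \oplus H^6) \otimes \cO_U \;\supset\; F^1 = (H^0 \oplus H^2) \otimes \cO_U \;\supset\; F^2 = \cO_U \cdot (1-c_1).
\end{equation}
For a Fano threefold, mirror symmetry predicts that this comes from a family of $K3$ surfaces, and is modular. That was established by Golyshev \cite{golyshev} for $b = 1$. For higher Picard rank, modularity of the mirror families is proved in \cite{dhkop}. Both works go through the classification of Fano threefolds.

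\subsection{New results}\label{subsec:new}
Our argument runs in the other direction: it proves modularity first, and deduces restrictions on the topology from that.

\begin{theorem} \label{th:bound} (Proved in Section \ref{subsec:conclusion})
Let $M$ be a closed monotone symplectic six-manifold, which is Lefschetz and rationally connected.

(i) $b_2(M) \leq 107$.

(ii) If $b_2(M) \geq 3$, the quadratic form $\int_M c_1 \alpha^2$ on $H^2(M;\bQ)$ has signature $(1,b_2(M)-1)$. Up to isomorphism and rescaling, only finitely many rational quadratic forms occur in this way.
\end{theorem}

For a lattice $L$ of signature $(2,b)$, let $\bD$ be the associated type IV domain, and $O^+(L)$ the group of isometries of $L$ which preserve $\bD$.

\begin{theorem} \label{th:modular} (Proved in Sections \ref{subsec:comparison}--\ref{subsec:finite})
In the same situation, suppose that $b \geq 3$.

(i) $(\cV,\hat\nabla,F^*)$ underlies a real variation of Hodge structure with Hodge numbers $(1,b,1)$, polarized by $\langle\cdot,\cdot\rangle$. Its period map, from the universal cover of $U$ to $\bD$, is a local isomorphism.

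(ii) Over a finite \'etale cover of $U$, the connection $\cV$ is a direct summand of $\End(H^1_{\mathit{dR}})$ for an abelian scheme.

(iii) There is a finite \'etale cover $U' \rightarrow U$, with $U'$ uniruled, over which the variation has an integral structure $L$. The period map $U' \rightarrow O^+(L)\backslash\bD$ is dominant, and the monodromy group has finite index in $O^+(L)$.

(iv) As $M$ varies, the image of $\pi_1(U)$ in $\mathit{Aut}(\bD)$ ranges over finitely many conjugacy classes of lattices.
\end{theorem}

Rational connectedness is used only to obtain the following:

\begin{theorem} \label{th:irreducible} (Proved in Section \ref{subsec:sub})
If $M$ is Lefschetz and rationally connected, and $b \geq 3$, then the quantum connection \eqref{eq:quantum} is irreducible.
\end{theorem}

\begin{remark}
The number $107$ comes from Ma's theorem on the Kodaira dimension of orthogonal modular varieties \cite{ma}, and is presumably far from sharp. We obtain no bound on $c_1^3$ or $b_3$, and no information for $b \leq 2$. Theorem \ref{th:modular} is in the direction of the conjectures in \cite{kkp}, but we do not compare $L$ with the Gamma-integral structure.
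\end{remark}

\subsection{The method}\label{subsec:method}
Chen \cite{chen} used quantum Steenrod operations to control the singularity of the quantum connection at infinity. Pomerleano and Seidel \cite[Proposition 1.7]{ps} then proved that the operation for $c_1$ equals the $p$-curvature, and Rezchikov \cite{rezchikov} extended that to all divisor classes. That identity is our only input from symplectic geometry, beyond the standard properties of Gromov-Witten invariants and quantum Steenrod operations. We apply it twice.

First, it determines the $p$-curvature of $\cV$ to a large extent (Proposition \ref{th:null}). This serves as a substitute for the Fontaine-Laffaille structure in \cite[Section 1d]{ps}, which requires an anticanonical divisor and the Fukaya category. Second, it shows that the quantum connection is, to leading order, its own Frobenius antecedent in the sense of Dwork's theory. That leads to Theorem \ref{th:irreducible}.

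An irreducible local system has a harmonic metric. The large radius limit forces the Higgs field to have maximal rank, and an argument in the style of Siu \cite{siu} and Carlson-Toledo \cite{carlson-toledo} then turns the metric into a variation of Hodge structure. That variation is cohomologically rigid, hence integral \cite{esnault-groechenig, klevdal-patrikis}. At this stage, it has no known relation to the filtration \eqref{eq:v}, and its field of definition is unknown. We settle both points by comparing Proposition \ref{th:null} with Katz' formula for $p$-curvature \cite{katz72}.

{\em Structure of the paper.} Section \ref{sec:regularized} contains the elementary theory of $\cV$. Sections \ref{sec:p-curvature} and \ref{sec:irreducible} are the two applications of quantum Steenrod operations. Section \ref{sec:hodge} constructs and identifies the Hodge structure, and Section \ref{sec:bounded} derives the finiteness statements. Throughout, $M$ is assumed to be Lefschetz, with $b \geq 3$.

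\section{The regularized connection}\label{sec:regularized}
This section checks the basic properties of \eqref{eq:regularized}, and describes $\cV$ as a Laplace transform in a way which survives reduction mod $p$.

\subsection{Conventions}
Degrees are halved, so $H^{2k}$ has degree $k$. The {\em order} of $Q^A$ is $c_1(A)$. If $X \in \End(H)$ has degree $j$, the {\em weight} of $Q^AX$ is $c_1(A)+j$. All terms of $C_\alpha$ have weight $1$, hence order $\leq 4$. The substitution $Q^A \mapsto q^{c_1(A)}Q^A$ is written as $Q \mapsto qQ$. With $X^t$ the adjoint for the Poincar\'e pairing, we have $\deg^t = 3-\deg$ and
\begin{equation} \label{eq:identities}
C_\alpha^t = C_\alpha, \quad [C_\alpha,C_\beta] = 0, \quad \partial_\alpha C_\beta = \partial_\beta C_\alpha, \quad \partial_{c_1}C_\alpha = C_\alpha - [\deg,C_\alpha].
\end{equation}

Only finitely many $A \neq 0$ contribute to the small quantum product, and they have $c_1(A)>0$. Fix integral classes $\alpha_1,\dots,\alpha_b$ which form a basis of $H^2$, are positive on those $A$, and have $c_1$ as a positive linear combination. Let $\Lambda_+ \subset \Lambda$ be the monoid where all $\alpha_i \geq 0$. Power series in $Q$ will always be supported on $\Lambda_+$. By the {\em cusp}, we mean the map from a small punctured polydisc to $U$ given by $Q^A = \prod_i t_i^{\alpha_i(A)}$.

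The Lefschetz property implies that $H^2$ generates the ring $H$. By induction on degree, it generates the quantum cohomology ring over $\bC[\Lambda_+]$ as well. Primes $p$ are always taken to be sufficiently large, depending on $M$. In particular, $H^*(M;\bZ)$ has no $p$-torsion, and the generation statements hold over $\bZ_p$ and $\bF_p$.

\subsection{The conformal structure}
Write $\cE = H \otimes \cO_U$, with the structures \eqref{eq:regularized}. By \eqref{eq:identities},
\begin{equation}
\partial_\alpha K = K(C_\alpha - [\deg,C_\alpha])K = KC_\alpha(\deg-1)K + K(2-\deg)C_\alpha K.
\end{equation}
This says that the symmetric pairing $\langle\cdot,\cdot\rangle$ is covariantly constant. Together with \eqref{eq:identities}, it also shows that $\hat\nabla$ is flat. The subbundle $\cV$ is the image of $2-\deg$, hence is preserved by $\hat\nabla$. Its orthogonal is $(1-C_{c_1})H^2 \otimes \cO_U$, where the pairing is
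\[
\langle (1-C_{c_1})\alpha,(1-C_{c_1})\beta \rangle = -\textstyle\int_M c_1\alpha\beta.
\]
That is nondegenerate, and therefore so is the pairing on $\cV$. The section $\eta = 1-c_1$ satisfies
\begin{equation} \label{eq:eta}
\langle \eta,x \rangle = \textstyle\int_M x, \qquad \hat\nabla_\alpha \eta = \alpha.
\end{equation}
Hence $F^2$ is a null line, $F^1 = (F^2)^\perp$, and $\partial_\alpha \mapsto \hat\nabla_\alpha\eta$ is an isomorphism $TU \cong F^1/F^2$.

Let $V$ be the local system of flat sections of $\cV$; we use the same letter for its fibre. By what we have just seen, $F^2$ defines a local isomorphism $\phi$ from the universal cover of $U$ to the quadric of null lines in $V$. It pulls back the conformal structure of the quadric to the class of the nondegenerate form
\begin{equation} \label{eq:g}
g(\partial_\alpha,\partial_\beta) = (\alpha,K\beta).
\end{equation}
Since $\langle \eta, \hat\nabla_\alpha\hat\nabla_\beta\eta\rangle = -g(\partial_\alpha,\partial_\beta)$, the section $\eta$ and its derivatives generate $\cV$.

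For a null line $\ell \subset V$, let $\fn_\ell \subset \mathfrak{so}(V)$ consist of the elements which map $\ell^\perp$ to $\ell$, and kill $\ell$. This is an abelian subalgebra of dimension $b$.

\begin{lemma} \label{th:cusp}
The monodromy of $V$ at the cusp is unipotent. Its logarithms extend linearly to an isomorphism $H^2 \rightarrow \fn_\ell$, $\alpha \mapsto N_\alpha$, for some $\ell$. Moreover, $N_\alpha N_\beta$ is $\int_M c_1\alpha\beta$ times a fixed endomorphism of rank one.
\end{lemma}

\begin{proof}
The connection has logarithmic poles at $t = 0$, and the pairing stays nondegenerate there. The residue of $\hat\nabla_\alpha$ is $(2-\deg)(1-c_1)^{-1}\alpha$. It acts by $\eta \mapsto \alpha$, by $\beta \mapsto -c_1\alpha\beta$ for $\beta \in H^2$, and by $\pt \mapsto 0$.
\end{proof}

\subsection{The Laplace transform}\label{subsec:laplace}
On $\cN = H \otimes \cO_U[q]$, consider the commuting operators
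\begin{equation}
\nabla_\alpha = \partial_\alpha + C_\alpha(qQ), \qquad D = q\partial_q + C_{c_1}(qQ) - q.
\end{equation}
Let $\cW = \cN/D\cN$, and let $\cW' \subset \cW$ be the image of $q\cN$. The quantum product at $qQ$ makes $\cN$ into a graded ring, where $q$ has degree $1$ and $\cO_U$ has degree $0$. Set $\cR = \cN/(c_1-q)$. Putting $q = 1$ in each degree, one sees that $c_1-q$ is not a zero divisor, and that
\begin{equation}
\cR_m = \big(H^{\leq 2m} \otimes \cO_U\big)/(1-C_{c_1})\big(H^{\leq 2m-2} \otimes \cO_U\big).
\end{equation}
So $\cR_0,\dots,\cR_3$ are locally free of ranks $1,b,b,1$, and $\cR_m = 0$ for $m > 3$. The algebra $\cR$ is generated by $H^2$. The map $x \mapsto \int_M Kx$ trivializes $\cR_3$. If $\epsilon$ is the corresponding generator, then
\begin{equation} \label{eq:socle}
q\,\alpha\,\beta = g(\partial_\alpha,\partial_\beta)\,\epsilon \quad \text{in } \cR.
\end{equation}

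Filter $\cN$ by degree. The leading part of $D$ is multiplication by $c_1-q$, and that of $\nabla_\alpha$ is multiplication by $\alpha$. Hence $\mathit{gr}\,\cW = \cR$, and $\cW$ is locally free of rank $2b+2$. Since $\cW/\cW' = (H/c_1H) \otimes \cO_U$, the submodule $\cW'$ is a subbundle of rank $b+2$. All of this works over $\bZ[1/n]$ for suitable $n$, and commutes with reduction mod $p$.

\begin{lemma} \label{th:laplace}
There is a horizontal isomorphism $\cV \cong \cW'$, defined over $\bQ$, and therefore also modulo all large primes.
\end{lemma}

\begin{proof}
On $q^j\cN/q^{j+1}\cN$, the operator $D$ acts by $j + c_1 \smile \cdot$. In characteristic zero it is therefore bijective on $\cN[q^{-1}]/\cN$, which means that $\cW = \cN[q^{-1}]/D\cN[q^{-1}]$. For $x,y \in \cE$ we have
\[
C_\alpha(qQ)\, q^{2-\deg}x = q^{3-\deg}C_\alpha x, \qquad
D(q^{2-\deg}y) = q^{2-\deg}(2-\deg)y - q^{3-\deg}K^{-1}y.
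\]
Taking $y = KC_\alpha x$ shows that $x \mapsto [q^{2-\deg}x]$ is a horizontal map $\cE \rightarrow \cW$. It sends $\eta$ to $[q^2-qc_1] = [q - Dq] = [q]$. The associated graded of $q\cN/Dq\cN$ is a free $\cR$-module with generator $q$, so $[q]$ and its derivatives generate $\cW'$. Hence $\cV$ maps onto $\cW'$, and their ranks agree.
\end{proof}

\begin{lemma} \label{th:fourier}
If the quantum connection is irreducible, then so is $\cV$.
\end{lemma}

\begin{proof}
The pullback of \eqref{eq:quantum} by $(Q,q) \mapsto qQ$ is an irreducible connection on $U \times \bC^*$. Its intermediate extension across $q = 0$ is a simple $\mathcal D$-module $\cM \subset \cN[q^{-1}]$. Because the residue at $q = 0$ is nilpotent, $\cM$ is generated from $\cN$ by applying $\nabla_{\partial_q}$.

Take the Fourier-Laplace transforms of $\cM \subset \cN[q^{-1}]$ in $q$-direction, with dual variable $\lambda$. This is an exact equivalence, so the transform of $\cM$ is simple. Both transforms are restrictions of $\mathcal D$-modules on $T \times \bC$ which are equivariant for $(Q,\lambda) \mapsto (sQ,s\lambda)$. Hence, over $\lambda \neq 0$ they are pulled back from the slice $\lambda = 1$, and restriction to that slice preserves the inclusion as well as simplicity. The restriction is the cokernel of $\nabla_{\partial_q}-1 = q^{-1}D$. It follows that the image of $\cM$ in $\cN[q^{-1}]/q^{-1}D\cN[q^{-1}]$ is simple. That is also the image of $\cN$, and multiplication by $q$ identifies it with $\cW'$.
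\end{proof}

\section{$P$-curvature}\label{sec:p-curvature}
In this section we work over $\bF_p$. The main result (Proposition \ref{th:null}) relates the $p$-curvature of $\cV$ to the conformal structure \eqref{eq:g}.

\subsection{Quantum Steenrod operations}
For integral $\alpha$, the $p$-curvature of the quantum connection in direction $\partial_\alpha$ is the linear endomorphism $\psi_\alpha = \nabla_\alpha^p - \nabla_\alpha$.

\begin{proposition} \label{th:steenrod}
There is a ring homomorphism $\Sigma$ from the even quantum cohomology ring over $\bF_p[\Lambda_+]$ to the $\bF_p[\Lambda_+]$-linear endomorphisms of the underlying module, such that $\Sigma(Q^A) = Q^{pA}$ and $\Sigma(\alpha) = \psi_\alpha$.
\end{proposition}

\begin{proof}
The quantum Steenrod operations $Q\Sigma_x$, for even classes $x$, are additive and multiplicative in $x$, and satisfy $Q\Sigma_{Q^Ax} = Q^{pA}Q\Sigma_x$; see \cite[Proposition 4.8]{seidel-wilkins}. They depend on an equivariant parameter $u$. By \cite[Theorem 1.1]{rezchikov}, which extends \cite[Proposition 1.7]{ps},
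\[
Q\Sigma_\alpha = (u\partial_\alpha + C_\alpha)^p - u^{p-1}(u\partial_\alpha + C_\alpha).
\]
Since $H^2$ generates, every $Q\Sigma_x$ is a polynomial in these operators. Now set $u = 1$.
\end{proof}

\subsection{The $p$-curvature of the Laplace transform}
Let $\hat\psi_\alpha$ be the $p$-curvature of $\cV$. For a tangent vector $v = \sum_i v_i\partial_{\alpha_i}$ at a point of $U(\bar\bF_p)$, write $\hat\psi(v) = \sum_i v_i^p\hat\psi_{\alpha_i}$.

\begin{proposition} \label{th:null}
For all $v$ one has $\hat\psi(v)^3 = 0$. If $g(v,v) = 0$, then $\hat\psi(v)^2 = 0$.
\end{proposition}

\begin{proof}
By extension of scalars, $\Sigma$ gives a homomorphism from the ring $\cN$ to the endomorphisms of $\cN$, with $\Sigma(f) = f^p$ for $f \in \cO_U[q]$, and $\Sigma(\alpha) = \nabla_\alpha^p-\nabla_\alpha$. Its values commute with $D$.

Set $D_0 = D+q$. The difference $\delta = D_0 - \nabla_{c_1} = q\partial_q - \partial_{c_1}$ commutes with $\nabla_{c_1}$, and satisfies $\delta^p = \delta$. Hence $D_0^p - D_0 = \Sigma(c_1)$. Since $[D_0,q] = q$, Jacobson's formula gives $(D_0-q)^p = D_0^p - q^p - q$. Therefore
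\begin{equation}
D^p - D = \Sigma(c_1-q).
\end{equation}
It follows that $\Sigma$ descends to an action of $\cR$ on $\cW$, in which $\alpha$ acts as the $p$-curvature.

For $0<j<p$, the operator $D$ is invertible on $q^j\cN/q^{j+1}\cN$. So $q\cN$ and $q^p\cN$ have the same image in $\cW$, which means that $\cW' = \Sigma(q)\cW$. In view of Lemma \ref{th:laplace}, the first claim now follows from $\cR_4 = 0$. The second follows from \eqref{eq:socle}, which gives $\hat\psi(v)^2\,\Sigma(q) = g(v,v)^p\,\Sigma(\epsilon)$.
\end{proof}

A connection on a curve whose $p$-curvature is nilpotent for almost all $p$ has regular singularities, with quasi-unipotent local monodromy \cite[Theorem 13.0]{katz70}. Applying that to all curves in $U$ gives:

\begin{corollary} \label{th:regular}
$\cV$ has regular singularities. Its local monodromy around the boundary divisors, in any normal crossing compactification of $U$, is quasi-unipotent.
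\end{corollary}

\section{Irreducibility}\label{sec:irreducible}
We will show that a subconnection of the quantum connection gives rise to an ideal in quantum cohomology which is independent of $Q$ (Proposition \ref{th:constant}). Such an ideal is incompatible with rational connectedness.

\subsection{Linear algebra}
Take $A \in \Lambda$ with $c_1(A) \neq 0$, and the hyperplane $A^\perp \subset H^2$.

\begin{lemma} \label{th:commutant}
Let $X \in \End(H)$ have degree $j$, and commute with the cup product by all $\alpha \in A^\perp$. If $j \leq -2$, or if $j = -1$ and $X^t = -X$, then $X = 0$.
\end{lemma}

\begin{proof}
Suppose $j \leq -2$. Given $\gamma \in H^4$, there is a nonzero $\alpha \in A^\perp$ with $\alpha\gamma = 0$, because $b \geq 3$. Then $\alpha X(\gamma) = 0$ with $X(\gamma) \in H^0$, so $X(\gamma) = 0$. Since $H^6 = A^\perp \cdot H^4$, we get $X = 0$.

Suppose $j = -1$. From $X(1) = 0$ we get $X(A^\perp) = 0$. Write $X(c_1) = a \in \bC$. For $\alpha \in A^\perp$, skew-symmetry gives $0 = (X(\alpha c_1),\alpha c_1) = a\int_M c_1\alpha^2$. A nondegenerate quadratic form in at least three variables does not vanish on a hyperplane, so $a = 0$. Hence $X$ vanishes on $H^2$, and by adjointness on $H^6$. It also vanishes on the hyperplane $c_1A^\perp \subset H^4$. The skew form $(X\cdot,\cdot)$ on $H^4$ then has rank $\leq 1$, hence is zero.
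\end{proof}

The Lemma asserts injectivity of a linear map defined over $\bZ$. So it remains true mod $p$, for the finitely many nonzero $A \in \Lambda_+$ of order $\leq 4$.

\subsection{A Frobenius antecedent}
We now work with power series whose coefficients are endomorphisms of $H^{\mathrm{even}}(M;\bQ_p)$. Such a series is called integral if its coefficients preserve $H^{\mathrm{even}}(M;\bZ_p)$. Set $Y^A = (-1)^{c_1(A)}Q^{pA}$. For series in $Y$, we count $Y^A$ as having order $c_1(A)$. Let $\rho$ be the ring automorphism of such series given by
\begin{equation}
\rho(Y^AX) = p^{c_1(A)+j}\,Y^AX \quad \text{for $X$ of degree $j$.}
\end{equation}

\begin{proposition} \label{th:antecedent}
There is an integral series $\Phi(Q)$ with constant term $1$, such that
\begin{equation} \label{eq:antecedent}
\Phi^{-1}\nabla_\alpha\Phi = \partial_\alpha + B_\alpha(Y),
\end{equation}
and such that up to order $4$, the series $p^{-1}\rho(B_\alpha)$ is integral and congruent to $C_\alpha(Y)$ mod $p$. Here, $\alpha$ ranges over integral classes.
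\end{proposition}

\begin{proof}
Define an anti-involution by $(Q^AX)^\dagger = (-1)^{c_1(A)+j}Q^AX^t$. Since $p$ is odd, the same formula holds with $Y$ in place of $Q$. We have $C_\alpha^\dagger = -C_\alpha$, and we will preserve that skewness by using only gauge transformations with $G^\dagger G = 1$. Any integral $G$ with constant term $1$ can be normalized to have this property, by passing to $G(G^\dagger G)^{-1/2}$. If $G = 1+Q^AX$ with $Q^AX$ skew, the normalization only adds terms divisible by $Q^{2A}$. If $G \equiv 1$ mod $p$, the same is true of its normalization.

{\em Step 1: removing monomials outside $p\Lambda$.} Proceed by induction on the order. A gauge transformation $1+Q^AX + \cdots$ changes the $Q^A$-coefficient of the connection matrix by $(\alpha(A) + \ad\alpha)X$. If $A \notin p\Lambda$, choose $\alpha$ such that $\alpha(A)$ is a unit. Then $\alpha(A)+\ad\alpha$ is invertible over $\bZ_p$, and we can remove the coefficient for that $\alpha$. The terms of lower order are supported on $p\Lambda$, so they do not contribute to the $Q^A$-coefficient of the curvature. Flatness therefore implies that the $Q^A$-coefficient now vanishes in every direction. In the limit we obtain \eqref{eq:antecedent}, with $B_\alpha$ integral and skew, and with constant term $\alpha \smile \cdot$.

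From now on, we use gauge transformations which are series in $Y$, and disregard terms of order $>4$.

{\em Step 2: arranging that $B_\alpha \equiv C_\alpha(Y)$ mod $p$.} Work mod $p$. Then $\partial_\alpha$ commutes with $B_\alpha$. Also, $B_\alpha^4$ has no constant term, so $B_\alpha^p = 0$. Hence $\Phi^{-1}\psi_\alpha\Phi = B_\alpha^p-B_\alpha = -B_\alpha$. By Proposition \ref{th:steenrod}, the $-B_\alpha$ satisfy all polynomial relations which hold between the $C_\alpha(Q^p)$. Conjugation by $(-1)^{\deg}$ takes $C_\alpha(Q^p)$ to $-C_\alpha(Y)$. So the $B_\alpha$ satisfy all relations between the $C_\alpha(Y)$.

Since $H^2$ generates, we can therefore define an endomorphism $G$ by $G(f(C(Y))1) = f(B)1$, for polynomials $f$ whose coefficients are scalar series in $Y$. It has constant term $1$, and $B_\alpha G = GC_\alpha(Y)$. By skewness, $G^\dagger G$ commutes with $C_\alpha(Y)$, so the normalization of $G$ satisfies the same equation. Lift $G$ to $\bZ_p$, normalize it, and apply it as a gauge transformation.

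{\em Step 3: improving the congruence.} Say that a series has {\em level} $\geq m$ if its image under $\rho$ is $p^m$ times an integral one. Thus $C_\alpha(Y)$ has level $\geq 1$. The difference $\Delta_\alpha = B_\alpha - C_\alpha(Y)$ is skew, divisible by $p$, and has no constant term. We need to make it have level $\geq 2$.

Suppose this holds in orders $<d$, and let $\Delta_{\alpha,A}$ be the term of $\Delta_\alpha$ for some $A$ of order $d \leq 4$. On multiples of $Y^A$, consider the commuting operators $e_\alpha = p\,\alpha(A) + \ad\alpha$. They raise the level by $1$. The operator $e_{c_1}$ is invertible over $\bQ_p$, and its inverse lowers the level by $1$. Both $\partial_\alpha+B_\alpha$ and $\partial_\alpha + C_\alpha(Y)$ are flat. Subtracting those two equations, and using the induction hypothesis, shows that $e_{c_1}\Delta_{\alpha,A} - e_\alpha\Delta_{c_1,A}$ has level $\geq 3$. With $Y^AX = e_{c_1}^{-1}\Delta_{c_1,A}$, we conclude that
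\begin{equation} \label{eq:level}
\Delta_{\alpha,A} - e_\alpha(Y^AX) \;\text{ has level } \geq 2.
\end{equation}
Decompose $X = \sum_j X_j$ by degree. In degrees $\leq 1-d$, a term of order $d$ and level $\geq 2$ is divisible by $p$. Since $\Delta_\alpha$ is divisible by $p$, it follows from \eqref{eq:level} that
\[
[\alpha,X_j] \text{ is divisible by $p$, for all integral } \alpha \in A^\perp \text{ and all } j \leq -d.
\]
Moreover $Y^AX$ is skew, which for $d = 1$ means that $X_{-1}^t = -X_{-1}$. By Lemma \ref{th:commutant} mod $p$, the sum $X' = \sum_{j \leq -d}X_j$ is integral and divisible by $p$.

Apply the normalization of $1-Y^AX'$. This keeps $\Delta_\alpha$ divisible by $p$, and in orders $\leq d$ its only effect is to subtract $e_\alpha(Y^AX')$. Afterwards, the components of $\Delta_{\alpha,A}$ of degree $\leq -d$ have level $\geq 2$ by \eqref{eq:level}. Those of degree $>-d$ have level $\geq 2$ because they are divisible by $p$. This completes the induction.
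\end{proof}

\subsection{Subconnections}\label{subsec:sub}
We return to complex coefficients.

\begin{proposition} \label{th:constant}
Suppose that \eqref{eq:quantum} has an algebraic subconnection of rank $r$. Then there is a graded subspace $Z \subset H$ of dimension $r$, which is preserved by $C_\alpha(Q)$ for all $\alpha$ and $Q$.
\end{proposition}

\begin{proof}
Let $S(Q)$ be the unique series with constant term $1$ such that
\begin{equation} \label{eq:s}
\partial_\alpha S + C_\alpha S = S\alpha.
\end{equation}
It converges near the cusp. Its coefficients are found recursively by inverting $c_1(A) + \ad c_1$, which shows that all terms of $S-1$ have weight $\geq 1$. Near the cusp, our subconnection is $S(Q)Z'$ for a subspace $Z' \subset H$. That subspace is invariant under monodromy, hence under the cup product with $H^2$.

Let $w$ span $\bigwedge^r Z' \subset \bigwedge^r H$. Let $w_0$ be its nonzero component of lowest degree, say $d_0$. Then $w_0$ spans $\bigwedge^r Z$, where $Z = \lim_{s \rightarrow 0} s^{\deg}Z'$ is graded and again invariant under $H^2$. Choose a linear function $\pi$ on $\bigwedge^r H$, supported in degree $d_0$, with $\pi(w_0) = 1$. Set
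\[
P = Sw/\pi(Sw), \qquad P_0 = Sw_0/\pi(Sw_0).
\]
By our observation about weights,
\begin{equation} \label{eq:positive}
\text{every homogeneous term $Q^Av$ of $P_0-w_0$ has } c_1(A) + \deg v - d_0 \geq 1.
\end{equation}

The series $P$ is the normalized Pl\"ucker vector of the subconnection. It is the expansion of a rational function, so its coefficients lie in a finitely generated subring of $\bC$. Enlarge that ring to contain the coordinates of $\pi$, as well as the nonzero coefficients of $P_0$ up to order $4$ and their inverses. By \cite{cassels}, the ring embeds into $\bZ_p$ for infinitely many $p$. Fix such an embedding, with $p$ large.

By Proposition \ref{th:antecedent}, $S = \Phi S'$, where $S'(Y)$ solves the analogue of \eqref{eq:s} for $B_\alpha$. The series
\[
P'(Y) = S'w/\pi(S'w) = \Phi^{-1}P/\pi(\Phi^{-1}P)
\]
is integral. Multiply each of its homogeneous terms $Y^Av$ by $p^{c_1(A)+\deg v-d_0}$. The outcome is
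\[
\tilde P = \tilde S\tilde w/\pi(\tilde S\tilde w), \quad \text{where } \tilde S = \rho(S'), \;\; \tilde w = p^{\deg-d_0}w.
\]
Here $\tilde w \equiv w_0$ mod $p$. If we rename $Y$ to $Q$, then $\tilde S$ solves \eqref{eq:s} with $p^{-1}\rho(B_\alpha)$ in place of $C_\alpha$. Up to order $4$, the recursion involves no division by $p$. So in that range $\tilde S \equiv S$, and $\tilde P \equiv P_0$ mod $p$.

By construction, the terms of $\tilde P$ which satisfy the inequality in \eqref{eq:positive} are divisible by $p$. On the other hand, the nonzero coefficients of $P_0$ up to order $4$ are units. Hence $P_0 = w_0$ up to order $4$, which means that $S$ preserves $Z$ up to that order. The same then holds for $C_\alpha = (S\alpha-\partial_\alpha S)S^{-1}$, which has no terms of higher order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:irreducible}]
Suppose that there is a nonzero proper subconnection, and take $Z$ as in Proposition \ref{th:constant}. It is a nonzero proper graded ideal for the cup product. Hence $\pt \in Z$ and $(Z,\pt) = 0$.

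Let $\ast_\tau$ be the big quantum product, where $\tau \in H$ is a formal parameter. We claim that all operators $x \ast_\tau \cdot$ preserve $Z$. Since $H^2$ generates, each of them is a polynomial in the $\alpha \ast_\tau \cdot$, with coefficients in $\bC[\Lambda][[\tau]]$. In particular, the claim holds at $\tau = 0$. Suppose that it holds modulo $(\tau)^k$. By the divisor axiom, the derivative of $\alpha \ast_\tau \cdot$ in direction $x$ equals $\partial_\alpha(x \ast_\tau \cdot)$. So $\alpha \ast_\tau \cdot$ preserves $Z$ modulo $(\tau)^{k+1}$, and then so do all the operators.

It follows that $(x \ast_\tau \pt,\pt) = 0$. Hence, all invariants in Definition \ref{th:hypotheses}(ii) with $k \geq 1$ vanish. By the divisor axiom, so do those with $k = 0$, which is a contradiction.
\end{proof}

From now on, assume that $M$ is rationally connected.

\begin{corollary} \label{th:v-irreducible}
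The local system $V$ is irreducible, and remains so on every connected finite \'etale cover of $U$.
\end{corollary}

\begin{proof}
Irreducibility follows from Theorem \ref{th:irreducible}, Lemma \ref{th:fourier} and Corollary \ref{th:regular}. The restriction to a subgroup of finite index is then semisimple. Each of its summands is invariant under $\fn_\ell$ by Lemma \ref{th:cusp}, and therefore contains $\ell$. So there is only one summand.
\end{proof}

\section{Hodge theory}\label{sec:hodge}
This section first constructs a Hodge structure on $V$ from the monodromy alone. We then show that its Hodge filtration is \eqref{eq:v}.

\subsection{Harmonic metrics}
Fix a decomposition of $V$ into a null line $\ell$, a dual null line, and their orthogonal complement. This gives a grading $\mathfrak{so}(V) = \fg_{-1} \oplus \fg_0 \oplus \fg_1$, with $\fg_{-1} = \fn_\ell$, and where $\fg_0$ is the linear conformal algebra. We need the classical computation of its prolongations, which holds for $b \geq 3$ \cite[Chapter I]{kobayashi}.

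\begin{properties} \label{th:prolongation}
Call a linear map $a$ from $\fg_{-1}$ to $\mathfrak{so}(V)$ symmetric if $[a(x),y] = [a(y),x]$.

(i) $z \mapsto [z,\cdot]$ is an isomorphism from $\fg_1$ to the space of symmetric maps $\fg_{-1} \rightarrow \fg_0$.

(ii) Every symmetric map $\fg_{-1} \rightarrow \fg_1$ is zero.

(iii) (Liouville's theorem) A holomorphic conformal isomorphism between connected open subsets of the $b$-dimensional quadric is induced by an element of $O(V)$.
\end{properties}

Consider the scheme of $b$-dimensional abelian subalgebras of $\mathfrak{so}(V)$. Its tangent space at $\fn_\ell$ consists of the symmetric maps to $\fg_0 \oplus \fg_1$, hence has dimension $b$. That is also the dimension of the quadric of all $\ell$. Therefore:
\begin{equation} \label{eq:component}
\text{the subalgebras $\fn_\ell$ form a connected component of that scheme.}
\end{equation}

We also use the following results of Mochizuki \cite[Theorems 25.28 and 12.22]{mochizuki}.

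\begin{properties} \label{th:mochizuki}
(i) An irreducible local system on a smooth quasi-projective variety has a tame purely imaginary pluriharmonic metric $h$, unique up to a constant. The flat connection decomposes as $\nabla^h + \theta + \theta^*$, where $\nabla^h$ is unitary, and the Higgs field $\theta$ is a $(1,0)$-form with $\nabla^h\theta = 0$ and $[\theta \wedge \theta] = 0$.

(ii) On a punctured polydisc at infinity where the monodromy is unipotent, the Higgs bundle has a canonical locally free extension, compatible with duals, on which $\theta$ has logarithmic poles. There is a limit mixed twistor structure, with one morphism to its Tate twist for each coordinate. Its fibre at $0 \in \bC P^1$ is the fibre of that extension at the origin, with the residues of $\theta$. Its fibre at $1$ is that of the local system, with the logarithms of monodromy (up to a constant factor).
\end{properties}

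Recall that a morphism of mixed twistor structures has constant rank over $\bC P^1$ \cite{simpson}.

\begin{proposition} \label{th:vhs}
For any automorphism $\sigma$ of $\bC$, the conjugate local system $V^\sigma$ underlies a polarized real variation of Hodge structure with Hodge numbers $(1,b,1)$. Its period map is a local isomorphism on the complement $U^\circ$ of a proper analytic subset.
\end{proposition}

\begin{proof}
We only use irreducibility, the orthogonal structure, and the fact that the logarithms of monodromy at the cusp form a basis of some $\fn_\ell$. Those properties are preserved by $\sigma$, which we therefore omit from the notation. By uniqueness, $h$ can be scaled to be self-dual. Then $h(x,y) = \langle x,\kappa y\rangle$ for a $\nabla^h$-parallel antilinear involution $\kappa$, and $\theta$ takes values in $\mathfrak{so}(V)$.

Let $\theta_\alpha$ be the residues of $\theta$ at the cusp. Because ranks are constant, they inherit the following properties from the $N_\alpha$. The map $\alpha \mapsto \theta_\alpha$ is injective; the common kernel is a line $\ell'$; some double product is nonzero; and all triple products vanish. By skewness, the images of the $\theta_\alpha$ span $(\ell')^\perp$. It follows that $\ell'$ is null, and that the $\theta_\alpha$ span $\fn_{\ell'}$.

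Let $U^\circ$ be the set where $\theta: TU \rightarrow \mathfrak{so}(V)$ is injective. It is connected, and contains all points close to the cusp. By \eqref{eq:component}, the image of $\theta$ at each $x \in U^\circ$ is $\fn_{\ell(x)}$, for a null line $\ell(x)$. Set $V^{0,2} = \ell(x)$ and $V^{2,0} = \kappa\ell(x)$, and let $V^{1,1}$ be their orthogonal complement. This decomposition is $h$-orthogonal. It grades $\mathfrak{so}(V)$, and $\theta$ becomes an isomorphism $TU^\circ \cong \fg_{-1}$.

Let $a$ be the $\fg_1$-component of $\nabla^h$, which is a one-form. The $\fg_0$-component of the equation $\nabla^h\theta = 0$ reads $[a \wedge \theta] = 0$. Then $a^{1,0} = 0$ by Property \ref{th:prolongation}(ii), and $a^{0,1} = 0$ by the injectivity in Property \ref{th:prolongation}(i). The $\fg_{-1}$-component of $\nabla^h$ is $-a^*$, so it vanishes too. Hence the decomposition is $\nabla^h$-parallel. It extends to $U$ by parallel transport, since $U \setminus U^\circ$ has real codimension $\geq 2$.

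This is a complex variation of Hodge structure. The involution which equals $\kappa$ on $V^{2,0} \oplus V^{0,2}$, and $-\kappa$ on $V^{1,1}$, is flat. It defines a real structure of signature $(2,b)$.
\end{proof}

\subsection{Integrality}

\begin{lemma} \label{th:rigid}
For any finite \'etale cover $X \rightarrow U$, with normal crossing compactification $\bar X$, the intersection cohomology $\mathit{IH}^1(\bar X;\mathfrak{so}(V))$ vanishes.
\end{lemma}

\begin{proof}
This group carries a real Hodge structure of weight one. By its description as $L^2$-cohomology \cite{cks, kashiwara-kawai}, classes in its Hodge subspace $F^1$ come from the hypercohomology of $F^1\Omega^*_X(\mathfrak{so}(V))$, where the filtration is the one from Proposition \ref{th:vhs}. Over the preimage $X^\circ$ of $U^\circ$, the graded pieces of that complex which are nonzero in degrees $\leq 1$ begin with
\[
\fg_1 \rightarrow \Omega^1 \otimes \fg_0 \rightarrow \Omega^2 \otimes \fg_{-1}, \qquad
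0 \rightarrow \Omega^1 \otimes \fg_1 \rightarrow \Omega^2 \otimes \fg_0.
\]
Both are exact in degrees $0$ and $1$, by Properties \ref{th:prolongation}(i) and (ii). Hence, classes in $F^1\mathit{IH}^1$ vanish on $X^\circ$. The restriction maps $\mathit{IH}^1 \rightarrow H^1(X) \rightarrow H^1(X^\circ)$ are injective, the second one because $\pi_1(X^\circ) \rightarrow \pi_1(X)$ is onto. So $F^1\mathit{IH}^1 = 0$. A real Hodge structure of weight one is spanned by $F^1$ and its conjugate, which completes the proof.
\end{proof}

\begin{proposition} \label{th:integral}
The traces of the monodromy of $V$ generate a totally real number field $\bK$. The monodromy preserves an $\cO_{\bK}$-lattice in a quadratic space $V_{\bK}$ over $\bK$, which has signature $(2,b)$ at each real place.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.2]{klevdal-patrikis}, an irreducible representation of a quasi-projective fundamental group in a connected semisimple group is defined over the integers of a number field, provided that it has quasi-unipotent local monodromy, and that $\mathit{IH}^1$ of the adjoint local system vanishes. That applies to $\mathit{SO}(V)$, on the cover of degree $\leq 2$ which trivializes $\det V$. Any other monodromy transformation is determined up to sign by its conjugation action on that subgroup, and its square lies in the subgroup. So all traces are integers in a number field $\bK$.

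The $\bK$-span of the monodromy group is a central simple algebra. It contains the rank one element $N_{c_1}^2$, hence is a matrix algebra. So $V$ is defined over $\bK$. Because the traces are integral, the $\cO_{\bK}$-span is an order, which preserves a lattice. The invariant form is unique up to a scalar, so a multiple of it is defined over $\bK$. By Proposition \ref{th:vhs}, every embedding of $\bK$ is real, and the signature there is $(2,b)$ or $(b,2)$. Rescale the form by an element of $\bK$ with suitable signs.
\end{proof}

\subsection{Comparing the filtrations}\label{subsec:comparison}
For each embedding $\sigma: \bK \rightarrow \bC$, let $\phi_\sigma$ be the period map of $V^\sigma$. Let $g_\sigma$ be the pullback of the conformal structure of the quadric by $\phi_\sigma$. This is a quadratic form on $TU$ with values in a line bundle, and is nondegenerate on $U^\circ$. We write $\iota$ for the given embedding of $\bK$.

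Recall the Kuga-Satake construction \cite{deligne}, here applied over $\bK$. On a finite \'etale cover $X \rightarrow U$, the monodromy lifts to a torsion-free arithmetic subgroup of $\mathit{Spin}(V_{\bK})$. Let that act by left multiplication on the Clifford algebra $\Cl(V_{\bK})$, considered as a $\bQ$-vector space. At each real place, Proposition \ref{th:vhs} induces a Hodge structure of weight one. Together, these form a polarizable variation with an invariant lattice. By \cite{borel}, that comes from an abelian scheme over $X$, with an action of an order in $\bK$. Its first de Rham cohomology splits as $\bigoplus_\sigma \cH_\sigma$, and has the following properties.

\begin{properties} \label{th:ks}
(i) The Kodaira-Spencer map $F^1\cH_\sigma \rightarrow \cH_\sigma/F^1\cH_\sigma$ in direction $v$ has determinant equal to a power of $g_\sigma(v,v)$, up to a unit. Indeed, it is Clifford multiplication by the product of a generator of $(V^\sigma)^{0,2}$ and the vector in $(V^\sigma)^{1,1}$ which represents $d\phi_\sigma(v)$.

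(ii) Left multiplication gives horizontal embeddings $\cV \subset \Cl(\cV) \subset \End(\cH_\iota)$. They are algebraic, because all those connections are regular (Corollary \ref{th:regular}). The subalgebra $\Cl(\cV)$ is the commutant of the flat endomorphisms given by right multiplication.
\end{properties}

\begin{proposition} \label{th:same}
For every $\sigma$, the form $g_\sigma$ is proportional to $g$.
\end{proposition}

\begin{proof}
Spread out all the data over a finitely generated ring $R \subset \bC$, which contains the integers of the Galois closure of $\bK$, and in which enough primes are inverted. Consider the closed points of $\mathrm{Spec}\,R$ at which $\sigma(a)^p = \iota(a)$ for all $a \in \cO_{\bK}$, where $p$ is the residue characteristic. By Chebotarev's theorem, they are Zariski dense. So it is enough to prove proportionality over the algebraic closure of the residue field at such a point.

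Take a tangent vector $v$, and let $\xi$ be the $p$-curvature of $\cH_\iota$ in direction $v$. By \cite[Theorem 3.2]{katz72}, the $p$-curvature of an abelian scheme factors through a map between the two graded pieces of the conjugate filtration. Up to sign, the Cartier isomorphism identifies that map with the Frobenius pullback of the Kodaira-Spencer map. The Cartier isomorphism commutes with endomorphisms. By our choice of closed point, it therefore takes the Frobenius pullback of the $\sigma$-component to the $\iota$-component. In view of Property \ref{th:ks}(i), we find that $\xi^2 = 0$, and that
\begin{equation} \label{eq:half-rank}
g_\sigma(v,v) \neq 0 \;\Longrightarrow\; \ker\xi = \mathrm{im}\,\xi.
\end{equation}
By Property \ref{th:ks}(ii), $\xi$ lies in $\Cl(\cV)$, and $\hat\psi(v)x = [\xi,x]$ for $x \in \cV$. Hence $\hat\psi(v)^2x = -2\xi x\xi$.

Suppose that $g(v,v) = 0$ but $g_\sigma(v,v) \neq 0$. By Proposition \ref{th:null}, $\xi x\xi = 0$ for all $x \in \cV$. By \eqref{eq:half-rank}, $\mathrm{im}\,\xi$ is then preserved by $\cV$, and hence by $\Cl(\cV)$. So $\xi\,\Cl(\cV)\,\xi = 0$. The Clifford algebra is semisimple, which forces $\xi = 0$, contradicting \eqref{eq:half-rank}. We have shown that $g_\sigma$ vanishes on the null cone of $g$. Since $g$ is nondegenerate in at least three variables, $g_\sigma$ is a multiple of it.
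\end{proof}

\begin{proof}[Proof of Theorem \ref{th:modular}(i) and (ii)]
By Proposition \ref{th:same} and Liouville's theorem, there are isometries $f_\sigma: V \rightarrow V^\sigma$ with $\phi_\sigma = f_\sigma \circ \phi$. This holds at first locally, and then on the whole universal cover by analytic continuation. Both $\phi$ and $\phi_\sigma$ are equivariant, and $\phi$ has open image. Hence $f_\sigma$ intertwines the monodromy up to signs:
\begin{equation} \label{eq:twist}
V^\sigma \cong V \otimes \chi_\sigma, \qquad \chi_\sigma: \pi_1(U) \rightarrow \{\pm 1\}.
\end{equation}
For $\sigma = \iota$, the map $f_\iota$ commutes with a subgroup of finite index, so it is a scalar by Corollary \ref{th:v-irreducible}. Therefore $\phi_\iota = \phi$, which proves (i). Part (ii) follows from Property \ref{th:ks}(ii) and the semisimplicity of polarized variations of Hodge structure.
\end{proof}

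\section{Boundedness}\label{sec:bounded}
The remaining input is that $U$ is covered by the curves $q \mapsto qQ$. These are rational, and have at most $2b+4$ punctures.

\subsection{Rational curves}
Let $U' \rightarrow U$ be the cover associated to the intersection of the kernels of the $\chi_\sigma$.

\begin{lemma} \label{th:uniruled}
For every $Q \in U$, the pullback of $U'$ to the curve $q \mapsto qQ$ has rational components. Hence $U'$ is uniruled.
\end{lemma}

\begin{proof}
Write $C = C_{c_1}(Q)$ and $\lambda = 1/q$. We have $C_{c_1}(qQ) = q^{1-\deg}Cq^{\deg}$. The substitution $x = q^{2-\deg}(\lambda-C)y$ turns the equation for flat sections $x$ of $\cE$ along our curve into
\begin{equation} \label{eq:okubo}
(\lambda-C)\,\partial_\lambda y = (1-\deg)y.
\end{equation}
Consider an eigenvalue of $C$ with multiplicity $m$. On germs of holomorphic functions at that point, the differential operator in \eqref{eq:okubo} has index $2b+2-m$ \cite{malgrange}. So it has at least that many independent holomorphic solutions. It follows that the local monodromy $\gamma$ satisfies $\mathrm{rank}(\gamma-1) \leq m$ on $\cE$, and hence also on $V$.

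Suppose that $\chi_\sigma(\gamma) = -1$. By \eqref{eq:twist}, the $(+1)$ and $(-1)$ eigenspaces of $\gamma$ on $V$ then have the same dimension, so $\mathrm{rank}(\gamma-1) \geq (b+2)/2$. The multiplicities $m$ add up to $2b+2$, so this can happen for at most three eigenvalues, even if we allow $\sigma$ to vary. It does not happen at $\lambda = \infty$, where the monodromy is unipotent. Our cover of the curve is therefore abelian of exponent $\leq 2$, and branched over at most three points. Its components have genus zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:modular}(iii)]
By \eqref{eq:twist}, the traces of $\pi_1(U')$ are rational integers. The argument from Proposition \ref{th:integral} then gives an invariant lattice $L$ of signature $(2,b)$. The period map $U' \rightarrow O^+(L)\backslash\bD$ is algebraic \cite{borel} and has open image, so it is dominant. A dominant map between smooth varieties has image of finite index on fundamental groups. Applying this at a torsion-free level shows that the monodromy group has finite index in $O^+(L)$.
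\end{proof}

\subsection{Finiteness of monodromy groups}\label{subsec:finite}
We use the relation between injectivity radius and the area of curves, as in \cite{hwang-to}.

\begin{proof}[Proof of Theorem \ref{th:modular}(iv)]
By \cite[Theorem 1.1]{ma}, the variety $O^+(L)\backslash\bD$ is of general type for every lattice of signature $(2,b)$ with $b \geq 108$. In our case it is uniruled, because it is dominated by the uniruled variety $U'$ of the same dimension. Hence
\begin{equation} \label{eq:107}
b \leq 107,
\end{equation}
and we may fix $b$. The identity component of $\mathit{Aut}(\bD)$ has index $\leq 2$, and is a simple Lie group of real rank two. Let $\Gamma$ be its intersection with the image of $\pi_1(U)$. This is a lattice, by (iii). Normalize the invariant metric on $\bD$ to have holomorphic sectional curvature $\leq -1$.

Suppose that a ball of radius $r > 1$ in $\bD$ embeds into $\Gamma\backslash\bD$. The period map to $\Gamma\backslash\bD$ is defined on a cover of $U$ of degree $\leq 2$, and has dense image. So there is a curve $q \mapsto qQ$ such that the image of its lift passes within distance $1$ of the center of the ball. The closure of that image is an algebraic curve, obtained by adding finitely many points. By the monotonicity formula in nonpositive curvature, it has area $\geq \pi(r-1)^2$. By the Schwarz lemma, that area is at most the hyperbolic area of the lifted curve, which is $\leq 4\pi(2b+2)$. So $r$ is bounded in terms of $b$.

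By \cite[Theorem 1.5]{abbgnrs}, for any sequence of pairwise non-conjugate lattices in a simple Lie group of higher rank, the quotients converge to the symmetric space in the Benjamini-Schramm sense. In particular, they contain arbitrarily large embedded balls. Hence, only finitely many conjugacy classes of $\Gamma$ occur. The image of $\pi_1(U)$ lies between $\Gamma$ and its normalizer, in which $\Gamma$ has finite index.
\end{proof}

\subsection{Conclusion}\label{subsec:conclusion}

\begin{proof}[Proof of Theorem \ref{th:bound}]
We may assume $b \geq 3$, and then (i) is \eqref{eq:107}.

For (ii), note that the $N_\alpha$ with $\alpha \in H^2(M;\bQ)$ are rational endomorphisms of $L$. So the null line $\ell$ from Lemma \ref{th:cusp} is rational. Choose $x \in L_{\bQ}$ outside $\ell^\perp$. By that Lemma, $\alpha \mapsto N_\alpha x$ is an isomorphism
\begin{equation} \label{eq:cusp-lattice}
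H^2(M;\bQ) \longrightarrow \ell^\perp/\ell,
\end{equation}
which pulls back the quadratic form to a nonzero rational multiple of $\int_M c_1\alpha^2$. The right hand side has signature $(1,b-1)$, so $\int_M c_1\alpha^2$ is indefinite.

Take the limit mixed Hodge structure along $q \mapsto qQ$, as $q \rightarrow 0$. The logarithm of monodromy is $N_{c_1}$, and its weight filtration is $\ell \subset \ell^\perp \subset L_{\bQ}$. The top graded piece has type $(2,2)$, which accounts for the one-dimensional $F^2$. So $\ell^\perp/\ell$ has type $(1,1)$. By \cite[Theorem 6.16]{schmid}, the form is definite on its primitive part. Under \eqref{eq:cusp-lattice}, that part is the orthogonal complement of $c_1$. Since $\int_M c_1^3 > 0$, and the whole form is indefinite, the signature must be $(1,b-1)$.

Finally, the logarithms of unipotent elements in the monodromy group span $\mathfrak{so}(L_{\bQ})$. So that group determines the quadratic space $L_{\bQ}$ up to rescaling. By Witt's theorem, it also determines $\ell^\perp/\ell$ up to rescaling. Finiteness now follows from Theorem \ref{th:modular}(iv).
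\end{proof}

\end{document}
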